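\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ocal{\mathcal{O}}
\newcommand\Acal{\mathcal{A}}
\newcommand\dibar{\bar\partial}
\newcommand\ord{\operatorname{ord}}
\newcommand\gon{\operatorname{gon}}
\newcommand\divisor{\operatorname{div}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\begin{center}
{\bf\LARGE Double points of proper holomorphic immersions\\[1mm]
of finite order into $\C^2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.8cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We show that Forster's embedding conjecture for open Riemann surfaces fails in every
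class of maps of finite order which tend to infinity at a polynomial rate.
Let $\lambda\ge1\ge\alpha>0$, and let $R$ be any compact Riemann surface of genus
greater than $105\lambda^3/\alpha$. For all but countably many $p\in R$ there is no
holomorphic embedding $f\colon R\setminus\{p\}\to\C^2$ satisfying
$c|z|^\alpha\le|f|\le\exp(C|z|^\lambda)$ near $p$, where $1/z$ is a coordinate at $p$.
If $R$ is general, the number of double points of such an immersion is bounded below
linearly in the genus. One ingredient is a transcendental B\'ezout theorem for properly
parametrized curves in $\C^2$.

\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} Riemann surface, proper holomorphic embedding,
double point, finite order, transcendental B\'ezout problem

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 32H02, 32Q40, 32H30; 30D20, 14H40
}
\end{quote}

\section{Introduction}\label{sec:intro}

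Let $R$ be a compact Riemann surface of genus $g$, let $p\in R$, and put
$S=R\setminus\{p\}$. Choose a local holomorphic coordinate $1/z$ centered at $p$.
Given $\lambda\ge1$ and $0<\alpha\le1$, we say that a holomorphic map
$f\colon S\to\C^2$ is {\em of type $(\lambda,\alpha)$} if there are constants $c,C>0$ with
\begin{equation}\label{eq:type}
   c|z|^\alpha\le|f(z)|\le\exp(C|z|^\lambda)\qquad\text{for all large } |z|.
\end{equation}
The upper bound says that $f$ has finite order, and the lower bound is the
{\L}ojasiewicz form of properness. Nonconstant algebraic maps, graphs of entire functions
of finite order, and their images under polynomial automorphisms of $\C^2$ all satisfy
\eqref{eq:type} for some $\lambda$ and $\alpha$.

Our starting point is the following theorem. For open Riemann surfaces, proper
immersions into such targets were obtained earlier by Andrist and Wold \cite{AW}.

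\begin{theorem}\label{th:F}
{\rm (Forstneri\v c \cite[Theorem 1.2]{F1}.)}
Each homotopy class of maps from a Stein manifold of dimension $d$ to a Stein manifold
of dimension $2d$ with the density property or the volume density property contains a
proper holomorphic immersion with simple double points.
\end{theorem}

Here the double points are {\em simple} if they are transverse and no point has three
preimages. The paper \cite{F1} asks whether the dimensions in this theorem and in the
embedding theorem of \cite{AFRW} can be lowered. For the target $\C^{2d}$ with $d>1$,
double points can be avoided by the theorem of Eliashberg and Gromov \cite{EG} and
Sch\"urmann \cite{Sch}. The case $d=1$ is the conjecture of Forster \cite{Fo}
and of Bell and Narasimhan \cite{BN} that every open Riemann surface embeds properly
holomorphically into $\C^2$.

The conjecture is known for many planar domains and bordered surfaces
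\cite{GS,W,FW1,FW2}, and for certain surfaces with punctures \cite{KP}; see
\cite[Chap.\ 9]{F2} for a survey. It has no topological obstruction \cite{AL,AF}.
Its algebraic analogue is false: if $S$ is a smooth affine plane curve, then
$(2g-2)p$ is a canonical divisor by the adjunction formula. This obstruction has no
evident transcendental counterpart, since the canonical bundle of $S$ is holomorphically
trivial, even by a section of finite order (compare Cornalba and Griffiths \cite{CG}).

We prove that there is nevertheless an obstruction in each of the classes
\eqref{eq:type}. Throughout the paper we put
\begin{equation}\label{eq:m}
   m=m(\lambda,\alpha)=\lfloor 105\lambda^3/\alpha\rfloor ,
\end{equation}
and $\gon R$ denotes the least degree of a nonconstant meromorphic function on $R$.

\begin{theorem}\label{th:main}
Let $\lambda\ge1$ and $0<\alpha\le1$, and let $R$ be a compact Riemann surface of genus
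$g>m$. The following hold for all but countably many points $p\in R$.
\begin{itemize}
\item[\rm(a)] There is no holomorphic embedding $R\setminus\{p\}\to\C^2$ of type
$(\lambda,\alpha)$.
\item[\rm(b)] Every holomorphic immersion $R\setminus\{p\}\to\C^2$ of type
$(\lambda,\alpha)$ with simple double points has at least $(\gon R-m-1)/2$ of them.
\end{itemize}
\end{theorem}

A general surface has $\gon R=\lfloor(g+3)/2\rfloor$ \cite{ACGH}, so the bound in (b)
is then at least $(g-2m)/4$. The exceptional set need not be empty. The curve $y^2=P(x)$,
with $P$ a squarefree polynomial of odd degree, has embeddings $(x,y+\phi(x))$ of
arbitrarily large finite order, obtained from entire functions $\phi$. On the other hand,
every $S$ has an algebraic embedding into $\C^3$ and an algebraic immersion into $\C^2$
with simple double points.

Theorem \ref{th:main} follows from a transcendental version of the adjunction formula.
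Let $K$ be a canonical divisor of $R$, and identify the Jacobian of $R$ with the quotient
of $H^0(K)^*$ by the period lattice.

\begin{theorem}\label{th:adj}
Let $f\colon S\to\C^2$ be a holomorphic immersion of type $(\lambda,\alpha)$ with exactly
$\delta$ double points, $0\le\delta<\infty$, all of them simple. Let $D$ be the divisor
formed by their $2\delta$ preimages. Then the class of
\[
   K+D-(2g-2+2\delta)\,p
\]
in the Jacobian is represented by a linear functional on $H^0(K)$ which annihilates
$H^0(K-mp)$.
\end{theorem}

For an algebraic map this class is zero. Thus maps of type $(\lambda,\alpha)$ can
move it in at most $m$ directions, however large the genus is.

The algebraic proof uses a defining function $F$ of the image. In our setting the
derivatives of $F$ along $f$ need not have finite order, so we work on $S\times S$
instead. We then need to know that distant parts of the curve do not come too close to each
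other. This is an instance of the transcendental B\'ezout problem. Cornalba and Shiffman
\cite{CS} showed that a map $\C^2\to\C^2$ of order zero can have isolated zeros whose
number grows arbitrarily fast; a B\'ezout bound is restored in \cite{BPPSS} by counting
zeros coarsely. For proper curves the actual intersections can be counted.
Let $\tau$ equal $\max(1,|z|)$ near $p$ and $1$ elsewhere on $S$
(see Sect.\ \ref{sec:prelim}).

\begin{theorem}\label{th:bezout}
Let $f_i\colon S_i\to\C^2$ $(i=1,2)$ be proper holomorphic maps of once punctured compact
Riemann surfaces, and let
$M(r)=1+\max_i\log^+\max_{\tau\le r}|f_i|$. If the solutions $(a,b)$ of $f_1(a)=f_2(b)$ are
isolated, then the number of those with $\tau(a)\tau(b)\le r$ is $O(M(e^4r)^2)$.
The same holds for the solutions with $a\ne b$ when $f_1=f_2$, provided that these are
isolated.
\end{theorem}

No growth hypothesis is made here. The proof is Jensen's formula for the exhaustion
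$\log\tau(a)+\log\tau(b)$, which is pluriharmonic except where $a$ or $b$ lies in a fixed
compact set.

Our results do not settle Forster's conjecture itself. They say nothing about
embeddings of infinite order, or about embeddings which tend to infinity more slowly than
every power of $|z|$, and the genus required in Theorem \ref{th:main} depends on $\lambda$ and
$\alpha$. It would be interesting to know whether $m$ can be chosen independent
of $\alpha$, and whether a single surface $S$ can be excluded for all $\lambda$.
We have not tried to optimize \eqref{eq:m}.

Sect.\ \ref{sec:prelim} contains the preliminaries and the proof of Theorem \ref{th:bezout}.
The main technical result, Lemma \ref{lem:main} in Sect.\ \ref{sec:main}, provides a
cutoff function which is {\em holomorphic} on a sublevel set of one component of $f$.
Its proof borrows the counting of tracts from the Denjoy--Carleman--Ahlfors theorem,
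and the use of bounded subharmonic functions from Wolff's proof of the corona theorem
\cite[Chap.\ VIII]{Ga}. Theorems \ref{th:adj} and \ref{th:main} are proved in
Sect.\ \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We normalize $z$ so that it maps a punctured neighborhood of $p$ onto $\{|z|>1/2\}$.
Put $\tau=\max(1,|z|)$ there and $\tau=1$ on the rest of $S$, and let
$S(r)=\{\tau\le r\}$. Primes denote derivatives with respect to $z$, and $dA$ is the area
element of the $z$-plane. The letters $c,C$ denote positive constants which may depend on
$S$, $f$ and the other fixed data, but not on the radii $r$ and $s$.
We fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$, and we write $\chi_r=\chi(\tau/r)$.

Let $dd^c=\frac i\pi\partial\dibar$, and let $\sigma_r$ be the normalized arc length on
$\{|z|=r\}$. Then $dd^c\log\tau=\sigma_1$. For a difference $q$ of subharmonic functions on
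$S$ we have Jensen's formula
\begin{equation}\label{eq:jensen}
   \int_S\log^+\frac r\tau\;dd^cq=\int q\,d\sigma_r-\int q\,d\sigma_1,\qquad r\ge1.
\end{equation}
Suppose that $\varphi\not\equiv0$ is meromorphic on $S$, with finitely many poles, and that
$\log|\varphi|\le C\tau^\lambda$ outside a compact set. By \eqref{eq:jensen}, $\varphi$ has
$O(r^\lambda)$ zeros in $S(r)$ and $\int|\log|\varphi||\,d\sigma_r=O(r^\lambda)$.
If $x\in\Ocal(S)$ satisfies this growth condition, then \eqref{eq:jensen} with
$q=\log(1+|x|^2)$ gives, for each fixed $R_0$,
\begin{equation}\label{eq:area}
   \int_{\{1<\tau\le r,\ |x|\le R_0\}}|x'|^2\,dA\le Cr^\lambda .
\end{equation}

We shall use three classical estimates of harmonic measure. The first is a consequence of
Beurling's projection theorem \cite[Sect.\ III.9]{GM}, the second of the Ahlfors--Beurling
length-area estimate \cite[Sect.\ IV.6]{GM}, and the third of Hall's lemma \cite[Chap.\ 12]{Du}.
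The constants in them are absolute.
\begin{itemize}
\item[(H1)] Let $E$ be a closed connected set meeting $\{|z|\le t\}$ and $\{|z|=r\}$, where
$t<r$. The harmonic measure of $\{|z|=r\}$ in $\{|z|<r\}\setminus E$ is at most
$C(t/r)^{1/2}$ at points with $|z|\le t$.
\item[(H2)] Let $Q$ be a sector of the annulus $\{2r<|z|<4r\}$ lying between two disjoint
arcs which join its boundary circles. At points with $|z|=3r$, the harmonic measure in $Q$ of
the circular part of $bQ$ is at most $C\exp(-cr^2/\mathrm{area}\,Q)$.
\item[(H3)] If a curve in $\{\Re\zeta>0\}$ meets every circle $|\zeta|=t'$ with $t'>t$, then its
harmonic measure at a point $\zeta$ is at least $c\Re\zeta/(t+|\zeta|)$.
\end{itemize}

Let $f_i=(x_i,y_i)\colon S_i\to\C^2$ be as in Theorem \ref{th:bezout}. After a linear change of
coordinates, $x_1$ and $x_2$ are nonconstant. Let $Z$ be the normalization of the curve
\[
   \{(a,b)\in S_1\times S_2: x_1(a)=x_2(b)\},
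\]
where the diagonal component is omitted if $f_1=f_2$. On $Z$ we consider the functions
\[
   w=y_1(a)-y_2(b),\qquad t=\tau(a)\tau(b).
\]
By hypothesis $w$ does not vanish identically on any component of $Z$. On each $S_i$ choose a
smooth positive strictly subharmonic function $\rho$ which equals $|z|^2+\mathrm{const}$ near
the puncture. Then $\vartheta=dd^c(\rho(a)+\rho(b))$ is a K\"ahler form on $S_1\times S_2$,
and we use it to measure forms.

\begin{lemma}\label{lem:bezout}
For $r\ge1$ the function $w$ has at most $CM(e^4r)^2$ zeros in $Z\cap\{t\le r\}$, and
\[
   \int_{Z\cap\{t\le r\}}\big|\log|w|\big|\;\vartheta\le Cr^2M(e^4r)^2 .
\]
\end{lemma}

\begin{proof}
Write $M=M(e^4r)$ and $\Omega=Z\cap\{t<e^3r\}\Subset Z$. The measure $\nu=dd^c\log t$ on $Z$ is the
sum of the pullbacks of $\sigma_1$ by the two projections. We first show that
\begin{equation}\label{eq:nu}
   \nu(\Omega)\le CM,\qquad \int_Z\log^+\frac1{|w|}\,d\nu<\infty .
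\end{equation}
For $|z(b)|=1$, formula \eqref{eq:jensen} bounds the number of solutions $a\in S_1(e^3r)$ of
$x_1(a)=x_2(b)$ by $CM-\int\log|x_1(a)-x_2(b)|\,d\sigma_1(a)$. The last integral is integrable
with respect to $\sigma_1(b)$. Together with the symmetric estimate this gives the first claim.
On the support of $\nu$ one of the points $f_1(a)$, $f_2(b)$ stays in a fixed compact set, and
both have the same first coordinate. Since the maps are proper, $|w|\ge1$ on the support of $\nu$
outside a compact subset of $Z$. On that compact set $\log|w|$ is $\nu$-integrable, because $\nu$
has a continuous potential. This proves \eqref{eq:nu}.

Let $\phi=c_1r^{-2}(\rho(a)+\rho(b))$, where the constant $c_1>0$ is chosen independent of $r$ such that
$0\le\phi\le1$ on $\Omega$. On $\Omega$ put
\[
   \Phi=\max\{\log t,\ \log r+1+\phi\},\qquad \Psi=\Phi-\log t .
\]
The function $\Phi$ is continuous and subharmonic, and $dd^c\Phi=c_1r^{-2}\vartheta$ on
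$\{t<er\}$. The function $\Psi$ is nonnegative, it vanishes where $t\ge e^2r$, and it is at least $1$
where $t\le r$. In particular $dd^c\Phi$ and $\nu$ have the same mass on $\Omega$.

The function $v=M+1-\log|w|$ is nonnegative on $\Omega$, and $dd^cv=-\divisor w$.
Hence $\int v\,dd^c\Psi=\int\Psi\,dd^cv$ reads
\[
   \int_\Omega v\,dd^c\Phi+\sum_{q\in\Omega}\ord_q(w)\,\Psi(q)=\int_\Omega v\,d\nu .
\]
By \eqref{eq:nu} the right hand side is at most $CM^2$. Both terms on the left are nonnegative.
The second one bounds the number of zeros. The first one gives the integral estimate, since
$|\log|w||\le v+M+1$ and $\int_\Omega dd^c\Phi\le CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bezout}]
Each solution in question is the image of a zero of $w$ on $Z$, so the first assertion of
Lemma \ref{lem:bezout} applies.
\end{proof}

Suppose now that $f_1=f_2$ is of type $(\lambda,\alpha)$, and let $\gamma$ be a smooth $(0,1)$-form on $Z$
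with compact support in $\{t\le r\}$. Stokes' theorem gives
$\int_Z\gamma\wedge dw/w=2\int_Z\log|w|\,\partial\gamma$. Since $2+2\lambda\le4\lambda$, we obtain
\begin{equation}\label{eq:key}
   \Big|\int_Z\gamma\wedge\frac{dw}w\Big|\le C\varepsilon\,r^{4\lambda}
   \qquad\text{if } |\partial\gamma|\le\varepsilon\vartheta \text{ on } Z .
\end{equation}

The next lemma shows that the conclusion of Theorem \ref{th:adj} is a real restriction.

\begin{lemma}\label{lem:jac}
Let $R$ have genus $g\ge2$, and let $m\ge1$ and $e\ge0$ be integers. Let $E$ be the set of points
$p\in R$ for which there is an effective divisor $D$ of degree $e$ on $R\setminus\{p\}$ such that the
class of $K+D-(2g-2+e)p$ is represented by a functional annihilating $H^0(K-mp)$.
If $E$ is uncountable, then $\gon R\le m+1+e$. If in addition $e=0$, then $g\le m$.
\end{lemma}

\begin{proof}
We work in countably many coordinate discs on $R$, and denote by $U$ local lifts of the Abel map
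to $H^0(K)^*$. The annihilator of $H^0(K-mp)$ is spanned by $U'(p),\dots,U^{(m)}(p)$, where derivatives
refer to the local coordinate. Write $D=\sum n_iq_i$ with distinct points $q_i\ne p$. The condition on
$p$ becomes
\begin{equation}\label{eq:osc}
   U_0+\sum_in_iU(q_i)=\sum_{j=0}^mc_jU^{(j)}(p),\qquad c_0=2g-2+e,
\end{equation}
where $c_1,\dots,c_m\in\C$ and the constant vector $U_0$ lies in a countable set.
The solutions $(p,q_i,c_j)$ thus form countably many analytic sets. If $E$ is uncountable, then $p$ is
nonconstant on an irreducible component of one of them. Hence \eqref{eq:osc} has a solution $q_i(p)$, $c_j(p)$
depending holomorphically on $p$ in some disc.

Let $k\ge0$ be the largest index with $c_k\not\equiv0$. Differentiating \eqref{eq:osc} gives a linear
relation between the vectors $U'(q_i)$ and $U'(p),\dots,U^{(k+1)}(p)$, in which the last vector has the
coefficient $c_k(p)$. So for $p$ in an open set, the divisor $(m+1)p+\sum q_i$ fails to impose independent
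conditions on $H^0(K)$. By the Riemann--Roch theorem it moves in a pencil, whence $\gon R\le m+1+e$.
If $e=0$, we may choose $p$ which is not a Weierstrass point, and then $m+1>g$.
\end{proof}

\section{The main lemma}\label{sec:main}

The sublevel sets of a transcendental function $x$ of finite order may contain long channels leading to
the puncture. An integral over such a channel has to be truncated, and a smooth cutoff would produce error
terms that we cannot control. The following lemma provides a holomorphic one.

\begin{lemma}\label{lem:main}
Let $\lambda\ge1$, $0<\alpha\le1$ and $R_0>0$, and let $x\in\Ocal(S)$ be nonconstant with
$\log|x|\le C\tau^\lambda$. For $s>1$ put
\[
   r=s^{15\lambda^2/\alpha},\qquad T=1+\log\max_{S(2s)}|x| .
\]
Let $V$ be the component of $\{\tau<16r,\ |x|<e^T\}$ which contains $S(2s)$, and let
$V'=V\cap\{2\le\tau\le8r\}$. For every sufficiently large $s$ there is a holomorphic function $\Theta$ on
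$V\cap\{\tau>1\}$, with $|\Theta|\le1$, such that
\begin{itemize}
\item[\rm(a)] $|\Theta-1|\le s^{-5\lambda}$ on $\{1<\tau\le s\}$,
\item[\rm(b)] $|\Theta|\le r^{-10\lambda}$ on $V\cap\{\tau\ge4r\}$,
\item[\rm(c)] $|\Theta'|\le Cr^{2\lambda}(\log r)^2\,|\Theta|$ on $V'$, and
\item[\rm(d)] $\displaystyle\int_{V'\cap\{|x|\le R_0\}}|\Theta'|\,|x'|\,\tau^{-\alpha}\,dA\le s^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
For large $s$ we have $1\le T\le Cs^\lambda$. Take the component of $\{\tau<16r,\ |x|<e^{2T}\}$ containing $V$,
and replace its part $S(1)$ by the disc $\{|z|\le1\}$. This gives a bounded domain $U$ in the $z$-plane which
contains $\{|z|\le2s\}$. It is simply connected by the maximum principle. Let $\varrho$ be the density of its
hyperbolic metric of curvature $-1$.

\smallskip
{\em Step 1: The geometry of $U$.}
The function $\log\max_{S(t)}|x|$ is unbounded and convex in $\log t$. Its value at $t=s^3$ therefore exceeds
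$2T$ if $s$ is large. Hence the connected set $\C\setminus U$ meets $\{|z|\le s^3\}$.

Let $z_0\in V'$. The set $V$ contains a path from $z_0$ to the circle $|z-z_0|=1$. We have $\log|x|\le T$ on this
path, and $\log|x|\le Cr^\lambda$ on the disc $|z-z_0|\le1$. By (H1) it follows that
$\log|x(z)|\le T+Cr^\lambda|z-z_0|^{1/2}$ on that disc. So $U$ contains the disc of radius $cr^{-2\lambda}$
about $z_0$. Since also $U\subset\{|z|<16r\}$, we get
\begin{equation}\label{eq:rho}
   \varrho\le Cr^{2\lambda}\ \text{ on } V',\qquad \varrho\ge c/r\ \text{ on } U .
\end{equation}

\smallskip
{\em Step 2: There are few channels.}
Let $W_1,W_2,\ldots$ be the components of $U\cap\{|z|>r\}$ which meet $V\cap\{\tau\ge4r\}$, and let $J$ be their number.
We claim that
\begin{equation}\label{eq:J}
   J\le C\log r .
\end{equation}
Join $S(2s)$ to a point of $W_j\cap V\cap\{\tau\ge4r\}$ by a path in $V$. The part of the path after its last visit to
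$\{|z|=r\}$ contains a simple arc in $W_j\cap V$ which crosses the annulus $\{2r\le|z|\le4r\}$.
Any $J'\ge2$ of these disjoint arcs cut the annulus into $J'$ sectors, one of which, $Q$, has area at most
$12\pi r^2/J'$. Some arc of the circle $|z|=3r$ joins the two sides of $Q$ within $Q$. This arc does not lie in $U$, since
the sides belong to different components $W_j$. Hence it contains a point at which $\log|x|\ge2T$. On the sides of
$Q$ we have $\log|x|\le T$, and on its circular part $\log|x|\le Cr^\lambda$. Now (H2) gives
$1\le T\le Cr^\lambda e^{-cJ'}$, which proves \eqref{eq:J}.

\smallskip
{\em Step 3: Construction of $\Theta$.}
Each $W_j$ is separated from $0$ in $U$ by a crosscut $\gamma_j\subset\{|z|=r\}$. Let $\omega_j$ be the harmonic measure of
$\gamma_j$ in $U\setminus\gamma_j$. By Step 1 and (H1),
\begin{equation}\label{eq:omega}
   \omega_j\le C(t/r)^{1/2}\quad\text{on } U\cap\{|z|\le t\},\qquad s^3\le t<r .
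\end{equation}
Let $\zeta_j$ map $U$ conformally onto the right half-plane so that $\zeta_j(0)>0$ and one end of $\gamma_j$ goes to $\infty$.
Put $t_j=\inf_{\gamma_j}|\zeta_j|$. By (H3),
\begin{equation}\label{eq:hall}
   \omega_j\ge c\,\frac{\Re\zeta_j}{t_j+|\zeta_j|}.
\end{equation}
Since $\omega_j(0)$ is small by \eqref{eq:omega}, we have $t_j>0$, and we rescale $\zeta_j$ so that $t_j=1$. Then
$\zeta_j(0)\le C(s^3/r)^{1/2}<1$. The set $\{|\zeta_j|<1\}$ is connected, contains $0$ and misses $\gamma_j$.
Therefore $|\zeta_j|\ge1$ on $W_j$. We define
\[
   h_j=\frac{\zeta_j}{1+\zeta_j},\qquad
   \Theta=\exp\Big(-20\lambda\log r\sum_{j=1}^Jh_j\Big).
\]
(If $J=0$, then $\Theta=1$.) We have $\Re h_j>0$ on $U$, and $\Re h_j\ge1/2$ where $|\zeta_j|\ge1$. This gives
$|\Theta|\le1$ and (b).

The Schwarz lemma on the disc $|z|<2s$ shows that $|h_j|\le|\zeta_j|\le3\zeta_j(0)$ for $|z|\le s$.
As $r\ge s^{15\lambda}$, it follows there that
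\[
   |\Theta-1|\le C(\log r)^2(s^3/r)^{1/2}\le C(\log r)^2s^{-6\lambda},
\]
which gives (a). Since $\varrho=|\zeta_j'|/\Re\zeta_j$, we have
\begin{equation}\label{eq:kj}
   |h_j'|=k_j\varrho,\qquad\text{where }\ k_j=\frac{\Re\zeta_j}{|1+\zeta_j|^2}\le\frac14 .
\end{equation}
Together with \eqref{eq:rho} and \eqref{eq:J} this gives (c).

\smallskip
{\em Step 4: Proof of {\rm(d)}.}
The Green function of $U$ with pole at $\zeta_j^{-1}(1)$ equals $-\frac12\log(1-4k_j)\ge2k_j$. By the Riesz
representation theorem, every bounded subharmonic function $q$ on $U$ satisfies
\begin{equation}\label{eq:riesz}
   \int_Uk_j\,\Delta q\le\pi\,(\sup q-\inf q).
\end{equation}
We apply this to two functions.

The first is $q=\max\{\log(1+|x|^2)+C_1\log|z|,\ C_2\}$ for $|z|>1$, extended by $C_2$ to the unit disc.
The constants are chosen so that the second entry is the larger one near $|z|=1$, and the first entry is the larger one for
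$|z|\ge2$. The oscillation of $q$ on $U$ is at most $C(T+\log r)\le Cs^\lambda$. Writing
$V''=V'\cap\{|x|\le R_0\}$, we obtain
\begin{equation}\label{eq:first}
   \int_{V''}k_j\,|x'|^2\,dA\le Cs^\lambda .
\end{equation}

The second is $q=-\varrho^{-\epsilon}$ with $\epsilon=1/\log r$. It is bounded independently of $r$ by \eqref{eq:rho}.
We have $\Delta\log\varrho=\varrho^2$, and Bieberbach's inequality gives $|\nabla\log\varrho|\le2\varrho$ because $U$ is
simply connected. Hence $\Delta q\ge\epsilon(1-4\epsilon)\varrho^{2-\epsilon}$. So $q$ is subharmonic, and by \eqref{eq:rho}
we have $\Delta q\ge c\varrho^2/\log r$ on $V'$. Therefore
\begin{equation}\label{eq:second}
   \int_{V'}k_j\,\varrho^2\,dA\le C\log r .
\end{equation}

Put $r_1=s^{3\lambda/\alpha}$, so that $r_1\ge s^3$ and $r=r_1^{5\lambda}$. By \eqref{eq:kj}, \eqref{eq:first},
\eqref{eq:second} and the Cauchy--Schwarz inequality,
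\[
   \int_{V''\cap\{\tau\ge r_1\}}|h_j'|\,|x'|\,\tau^{-\alpha}dA
   \le Cr_1^{-\alpha}s^{\lambda/2}(\log r)^{1/2}\le Cs^{-5/2}(\log r)^{1/2}.
\]
On $\{\tau\le r_1\}$ we have $k_j\le C\omega_j\le C(r_1/r)^{1/2}$ by \eqref{eq:hall} and \eqref{eq:omega}.
Using \eqref{eq:area} in place of \eqref{eq:first}, we get
\[
   \int_{V''\cap\{\tau\le r_1\}}|h_j'|\,|x'|\,dA
   \le C(r_1/r)^{1/4}r_1^{\lambda/2}(\log r)^{1/2}\le Cs^{-3/2}(\log r)^{1/2}.
\]
Since $|\Theta'|\le20\lambda\log r\sum_j|h_j'|$ and $J\le C\log r$, condition (d) holds for large $s$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:adj}]
We may assume that $g>m$, since otherwise either $H^0(K-mp)=0$ and there is nothing to prove, or the argument below applies
without change; all that it needs is $g\ge1$. Write $f=(x,y)$ with $x$ nonconstant. Let $\omega_0\ne0$ be a holomorphic
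$1$-form on $R$, and take $K=\divisor\omega_0$. Let $Z$ and $w$ be as in Sect.\ \ref{sec:prelim}, with $f_1=f_2=f$.

We first determine the zeros of $w$. Suppose that $dx$ vanishes to order $k$ at a point $q\in S$. Then $y$ is a local
coordinate at $q$, the curve $Z$ has $k$ smooth branches through $(q,q)$, and $w$ has a simple zero on each of them.
A simple double point $f(a)=f(b)$ gives simple zeros at $(a,b)$ and $(b,a)$. There are no other zeros. Thus the
second projection maps $\divisor w$ to $\divisor(dx)+D$.

Choose $2g$ embedded annuli $\Acal_i$ in the interior of $S(1)$ whose core curves form a basis of $H_1(R,\Z)$, and whose
closures avoid the zeros of $dx$ and the supports of $K$ and $D$. Let $u_i$ be a smooth real function on $\Acal_i$ which equals
$0$ near one boundary curve and $1$ near the other. The forms $\eta_i=du_i$, extended by zero, give a basis of $H^1(R,\Z)$.
Every $\omega\in H^0(K)$ can be written uniquely as
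\begin{equation}\label{eq:decomp}
   \omega=dA+\sum_i\Pi_i(\omega)\,\eta_i,\qquad A\in C^\infty(R),\quad A(p)=0 .
\end{equation}
The functionals $\Pi_i$ generate the period lattice. If $q$ lies outside the annuli, then the functional
$\omega\mapsto A(q)$ represents the class of $q-p$, because each $\eta_i$ has an integer integral along any path from $p$ to $q$.

From now on let $\omega\in H^0(K-mp)$. Then $A$ is holomorphic on $\{\tau>1\}$, and $|A|+|A'|\le C\tau^{-m-1}$ there.
We extend $A$ additively to divisors. The function $\varphi=dx/\omega_0$ has finitely many poles and satisfies
$\log|\varphi|\le C\tau^\lambda$ near $p$. Since $m+1>\lambda$, the series
\[
   \Sigma=\sum_{q\in S}\ord_q(dx)\,A(q)
\]
converges absolutely. We write $\equiv$ for equality up to a term $\sum n_i\Pi_i(\omega)$ with integers $n_i$ that do not
depend on $\omega$. The theorem asserts that $A(K)+A(D)\equiv0$. We shall prove
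\begin{equation}\label{eq:goal}
   \Sigma\equiv A(K)\qquad\text{and}\qquad\Sigma+A(D)\equiv0 .
\end{equation}

\smallskip
{\em Step 1: The first relation.}
The residue formula and \eqref{eq:decomp} give
\[
   -2\pi i\sum_{q\in S}\ord_q(\varphi)\,\chi_s(q)A(q)
   =\int_SA\,\dibar\chi_s\wedge\frac{d\varphi}\varphi-\sum_i\Pi_i(\omega)\int_S\eta_i\wedge\frac{d\varphi}\varphi .
\]
The first integral on the right equals $2\int\log|\varphi|\,\partial(A\,\dibar\chi_s)=O(s^{\lambda-m-1})$.
The other integrals lie in $2\pi i\Z$, since $\varphi$ has no zeros or poles on the annuli. Letting $s\to\infty$ we get
$\Sigma\equiv A(K)$.

\smallskip
{\em Step 2: The residue formula on $Z$.}
Choose $R_0\ge1$ with $|f|<R_0$ on $S(1)$, and then $r_0\ge2$ with $|f|\ge4R_0$ on $\{\tau\ge r_0\}$.
By \eqref{eq:type},
\begin{equation}\label{eq:ylarge}
   |y|\ge\max\{2R_0,\,c\tau^\alpha\}\qquad\text{on }\{\tau\ge r_0,\ |x|\le R_0\}.
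\end{equation}
For large $s$ let $r$, $T$, $V$ and $\Theta$ be given by Lemma \ref{lem:main}. Define
\[
   \psi=\chi_{4r}\big(\chi_{r_0}+(1-\chi_{r_0})\Theta\big)\ \text{ on } V,\qquad \psi=0\ \text{ on } S\setminus V .
\]
The part of $V$ in $\{\tau\le8r,\ |x|\le e^{T-1}\}$ is compact, and $\psi$ is smooth in a neighborhood of the set
$\{|x|\le e^{T-1}\}$. We shall use $\psi$ only on this set. On $V$ we have
\begin{equation}\label{eq:dpsi}
   d\psi=\chi_{4r}(1-\chi_{r_0})\,d\Theta+(1-\Theta)\,d\chi_{r_0}+\Theta\,d\chi_{4r}.
\end{equation}
The first term is of type $(1,0)$, so it does not contribute to $\dibar\psi$.

If $(a,b)\in Z$ and $\tau(b)\le2s$, then $|x(a)|=|x(b)|\le e^{T-1}$. Hence $\Xi=\psi(a)\chi_s(b)A(b)$ is a smooth
function with compact support on $Z$. The residue formula gives
\begin{equation}\label{eq:res}
   -2\pi i\sum_{q\in Z}\ord_q(w)\,\Xi(q)=\int_Zd\Xi\wedge\frac{dw}w=I_1+I_2-\sum_i\Pi_i(\omega)N_i ,
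\end{equation}
where
\begin{gather*}
   I_1=\int_Z\psi(a)A(b)\,\dibar\chi_s(b)\wedge\frac{dw}w,\qquad
   I_2=\int_Z\chi_s(b)A(b)\,\dibar\psi(a)\wedge\frac{dw}w,\\
   N_i=\int_Z\psi(a)\,\eta_i(b)\wedge\frac{dw}w .
\end{gather*}
We have $|\psi|\le1$, and $\psi\to1$ pointwise as $s\to\infty$ by Lemma \ref{lem:main}(a). By dominated convergence the sum on the
left of \eqref{eq:res} tends to $\Sigma+A(D)$. To prove the second relation in \eqref{eq:goal}, it remains to show that
$I_1,I_2\to0$ and that each $N_i$ converges to an element of $2\pi i\Z$. Note that $N_i$ does not depend on $\omega$.

\smallskip
{\em Step 3: The integrals $I_1$ and $I_2$.}
The integrand of $I_1$ is supported in $\{t\le16rs\}$. On its support $|A|+|A'|\le Cs^{-m-1}$, and
$|d\psi|\le Cr^{2\lambda}(\log r)^2$ by Lemma \ref{lem:main}(c). Since $s\le r^{1/15}$, estimate \eqref{eq:key} gives
\[
   |I_1|\le Cs^{-m-1}r^{2\lambda}(\log r)^2(rs)^{4\lambda}\le Cs^{-m-1}r^{7\lambda}
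   =Cs^{105\lambda^3/\alpha-m-1}.
\]
This tends to $0$ by \eqref{eq:m}.

We split $I_2$ according to the last two terms in \eqref{eq:dpsi}. The function $\chi_sA$ is bounded in the $C^1$ norm,
uniformly in $s$. The first part is supported in $\{t\le4r_0s\}$. By Lemma \ref{lem:main}(a), the Cauchy estimates and
\eqref{eq:key}, it is $O(s^{-5\lambda}s^{4\lambda})$. By Lemma \ref{lem:main}(b), (c) and \eqref{eq:key}, the second part is
$O(r^{-8\lambda}(\log r)^2(rs)^{4\lambda})$. Thus $I_2\to0$.

\smallskip
{\em Step 4: The limit of $N_i$.}
We fix $i$ and omit it from the notation. On $Z\cap\{b\in\Acal\}$ the function $w$ has no zeros, and the projection
$\pi(a,b)=a$ is locally biholomorphic with a bounded number of sheets. Hence
\[
   \kappa=\pi_*\Big(\eta(b)\wedge\frac{dw}w\Big)
\]
is a smooth $2$-form on $S$, supported in $\{|x|\le R_0\}$, and $N=\int_S\psi\kappa$. The direct image $x_*\eta$ is a smooth closed
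$1$-form on $\C$ with compact support in the disc of radius $R_0$. So $x_*\eta=dW$ for a unique smooth function $W$ with support in
that disc.

Let $\tau(a)\ge r_0$, $b\in\Acal$ and $x(a)=x(b)$. By \eqref{eq:ylarge} the principal branch $L=\log(1-y(b)/y(a))$ is defined, and
$dw/w=dy(a)/y(a)+dL$. Consequently, on $\{\tau\ge r_0\}$ we have
\begin{equation}\label{eq:beta}
   \kappa=d\beta,\qquad\beta=W(x)\frac{dy}y-\beta_1,\qquad\beta_1=\pi_*(L\,\eta).
\end{equation}
Both terms of $\beta$ are supported in $\{|x|\le R_0\}$, and \eqref{eq:ylarge} shows that
\begin{equation}\label{eq:beta1}
   |\beta_1|\le C|dx|/|y|\le C\tau^{-\alpha}|dx| .
\end{equation}
Since $\psi=1$ on $S(r_0)$, Stokes' theorem gives
\[
   N=N_0-\int_Vd\psi\wedge\beta,\qquad\text{where}\quad N_0=\int_{S(r_0)}\kappa-\oint_{|z|=r_0}\beta .
\]
The number $N_0$ does not depend on $s$.

We claim that $\int_Vd\psi\wedge\beta\to0$, and consider the three terms of \eqref{eq:dpsi} in turn. For the first one we have
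$d\Theta\wedge W(x)\,dy/y=0$, because $\Theta$ is holomorphic. By \eqref{eq:beta1} and Lemma \ref{lem:main}(d), what remains is $O(s^{-1})$.
The second term is supported in a fixed compact set and tends to $0$ uniformly. In the third term, the contribution of $\beta_1$ is
$O(r^{-10\lambda}r^{1+\lambda/2})$ by Lemma \ref{lem:main}(b) and \eqref{eq:area}. The contribution of $W(x)\,dy/y$ equals
\[
   2\int_V\log|y|\;\partial\big(\Theta\,W(x)\,\dibar\chi_{4r}\big).
\]
On the support of this integrand, $0\le\log|y|\le Cr^\lambda$ and $|\Theta|+|\Theta'|\le Cr^{-8\lambda}(\log r)^2$. By \eqref{eq:area} the
integral is $O(r^{-7\lambda}(\log r)^2(r^2+r^{1+\lambda/2}))$. This proves the claim, so $N\to N_0$.

\smallskip
{\em Step 5: $N_0\in2\pi i\Z$.}
The number $N_0$ depends linearly on $\eta=du$. If $u$ is replaced by a function $u_0$ with compact support in $\Acal$, then $W=x_*u_0$, and
\[
   \kappa=d\,\pi_*\Big(u_0\frac{dw}w\Big),\qquad\beta=\pi_*\Big(u_0\frac{dw}w\Big)-d\,\pi_*(u_0L).
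\]
In this case $N_0=0$ by Stokes' theorem. Hence $N_0$ is independent of the choice of $u$.

Choose a smooth core curve $\ell$ of $\Acal$ such that the curves $x|_\ell$ and $x|_{\{|z|=r_0\}}$ are transverse, and let $u$ tend to the function
which jumps from $0$ to $1$ across $\ell$. Then $\eta(b)$ tends to the current of integration over the preimage of $\ell$ in $Z$. Let $\tilde\ell$ be the
part of this preimage where $\tau(a)\le r_0$. It is a compact $1$-chain whose boundary consists of finitely many points $P=(a,b)$ with $|z(a)|=r_0$.
Let $\epsilon_P=\pm1$ be the jump of $u(b)$ at $P$ as $a$ runs along the circle in the positive direction. Then
$\partial\tilde\ell=-\sum\epsilon_PP$. On the circle, $W(x)$ tends to an integer valued step function to which each $P$ contributes the jump
$\epsilon_P$. In the limit,
\[
   N_0=\int_{\tilde\ell}\frac{dw}w-\oint_{|z|=r_0}W(x)\frac{dy}y+\sum_P\epsilon_PL(P).
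\]
Write $y(P)=y(a)$, so that $e^{L(P)}=w(P)/y(P)$. Exponentiating gives
\[
   e^{N_0}=\prod_Pw(P)^{-\epsilon_P}\cdot\prod_Py(P)^{\epsilon_P}\cdot\prod_P\Big(\frac{w(P)}{y(P)}\Big)^{\epsilon_P}=1 .
\]
This establishes \eqref{eq:goal}, and hence the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $g>m$, Lemma \ref{lem:jac} shows that the set $E$ defined there is countable for $e=0$. It is also countable for every $e$ with
$m+1+e<\gon R$. Let $p$ lie outside the union of these sets. An embedding of $R\setminus\{p\}$ of type $(\lambda,\alpha)$ would put $p$ in the set
with $e=0$ by Theorem \ref{th:adj}, so (a) holds. If an immersion of this type has finitely many double points, say $\delta$, all of them simple, then
$p$ lies in the set with $e=2\delta$. Hence $2\delta\ge\gon R-m-1$, which proves (b).
\end{proof}

\begin{remark}
The rate $|z|^\alpha$ in \eqref{eq:type} enters the proof only through \eqref{eq:ylarge}. Theorems \ref{th:main} and \ref{th:adj} therefore remain
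valid for proper maps $f=(x,y)$ with $\log|f|\le C\tau^\lambda$ and $x$ nonconstant which satisfy $|y|\ge c\tau^\alpha$ near $p$ on each of the sets
$\{|x|\le R_0\}$, with $c>0$ depending on $R_0$.
\end{remark}

\end{document}
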